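\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\OO{\mathcal O}
\def\HH{\mathcal H}
\def\VV{\mathcal V}
\def\FF{\mathcal F}
\def\Ad{\mathbb A}
\def\MM{\mathrm M}
\def\GL{\mathrm{GL}}
\def\tp{\mathsf T}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title[Invariant flags and biquadratic fundamental lemmas]{Invariant flags of lattices and\\ the biquadratic fundamental lemmas}
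\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Howard and Li attached two conjectures to a pair of nonisomorphic quadratic extensions of a nonarchimedean local field. One is a fundamental lemma for the spherical Hecke algebra of $\GL_{2n}$. The other is an arithmetic fundamental lemma, which equates an intersection number on Lubin--Tate space with the derivative of an orbital integral. We prove both for every $n$ and every such field, with wild ramification allowed. The orbital integrals are sums of generating functions for flags of invariant lattices. The symmetry of these functions, together with a count of lattices by profile, converts the derivative into an average of inverse resultants. The fundamental lemma is checked on products of one-row Hall--Littlewood functions, which we reach by Fourier transforms.
\end{abstract}
\maketitle
\tableofcontents

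\section{Introduction}

Let $F$ be a nonarchimedean local field with ring of integers $\OO$, uniformizer $\pi$ and residue field of size $q$. Let $K_1/F$ be the unramified quadratic extension and $K_2/F$ a ramified separable quadratic extension. The field $K_1K_2$ contains a third quadratic extension $K_3$, which is also ramified. Put $K_0=F\times F$ and write $\OO_i$ for the maximal order of $K_i$. We view an element $f$ of the spherical Hecke algebra $\HH$ of $\GL_{2n}(F)$ as a function of two lattices by setting $f(g\OO^{2n},g'\OO^{2n})=f(g^{-1}g')$. The index $[\Lambda:\Lambda']$ is the length of $\Lambda/\Lambda'$, extended additively to all pairs of lattices.

Howard and Li \cite{HL} define a polynomial invariant for a pair of embeddings of $(K_1,K_2)$, or of $(K_0,K_3)$, into a central simple algebra of degree $2n$. Two regular semisimple pairs \emph{match} if their invariants agree. The centralizer of such a pair is an \'etale algebra $L$ of degree $n$.

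\begin{definition}\label{def:orb}
For regular semisimple pairs $\beta:(K_1,K_2)\to\MM_{2n}(F)$ and $\alpha:(K_0,K_3)\to\MM_{2n}(F)$, put
\begin{align*}
O(\beta,f)&=\sum_{(\Lambda_1,\Lambda_2)}f(\Lambda_2,\Lambda_1),\\
O(\alpha,f,s)&=\sum_{(\Lambda_0,\Lambda_3)}f(\Lambda_3,\Lambda_0)\,(-1)^{i_+}q^{(i_--i_+)s/2}.
\end{align*}
Here $\Lambda_j\subset F^{2n}$ is an $\OO_j$-stable lattice, $\Lambda_0=\Lambda_0^+\oplus\Lambda_0^-$ is the splitting given by $K_0$, and $i_\pm=[\Lambda_3:\OO_3\Lambda_0^\pm]$. The sums run over $L^\times$-orbits. Each orbit is weighted by the inverse volume of its stabilizer, where $\vol(\OO_L^\times)=1$.
\end{definition}

These are the normalizations of Li and Mihatsch \cite[Sec.~2]{LM}, with $f(g)$ replaced by $f(g^{-1})$. Passing to dual lattices shows that $O(\beta,f)$ is unchanged if $K_1$ and $K_2$ trade places.

Now let $\mathbb D$ be the division algebra of quasi-endomorphisms of a formal $\OO$-module of dimension $1$ and height $2n$ over $\overline{\mathbb F}_q$. A regular semisimple pair $\beta:(K_1,K_2)\to\mathbb D$ defines two cycles in the Lubin--Tate deformation space, namely the loci where the actions of $\OO_1$ and $\OO_2$ deform. Write $I(\beta)$ for the length of their intersection. In this case $L$ is a field, and we denote its residue degree over $F$ by $r_L$. The two parts of the following problem are the biquadratic fundamental lemma and its arithmetic version \cite[Conj.~3.4.1 and 4.5.1]{HL}, in the normalization of \cite{LM}. The factor $r_L$ is explained in Remark \ref{rem:components}.

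\begin{problem}\label{prob:main}
Let $\alpha$ and $\beta$ be matching pairs.
\begin{enumerate}
\item If $\beta$ maps to $\MM_{2n}(F)$, show that $O(\alpha,f,0)=O(\beta,f)$ for all $f\in\HH$.
\item If $\beta$ maps to $\mathbb D$ and $\mathbf 1$ is the unit of $\HH$, show that
\[
\frac{1}{\log q}\,\frac{d}{ds}\Big|_{s=0}O(\alpha,\mathbf 1,s)=r_L\,I(\beta).
\]
\end{enumerate}
\end{problem}

Howard and Li settled the case $n=1$. Li \cite{Li2} proved both statements for $n=2$ and $f=\mathbf 1$. For general $n$ and $f=\mathbf 1$, he proved (1) when a certain commutator of the two embeddings is a unit. For orbits satisfying a maximal order condition, he also reduced both statements to their analogues for $K_1=K_2$. Those analogues are the fundamental lemma of Guo \cite{Guo} and the linear arithmetic fundamental lemma formulated in \cite{Li1}. They are not the subject of this paper, and our proofs do not assume them.

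Our main result combines Theorems \ref{thm:FL} and \ref{thm:AFL} below.

\begin{theorem}\label{thm:main}
Both statements in Problem \ref{prob:main} hold for every $n$, every nonarchimedean local field $F$ and every ramified separable quadratic extension $K_2/F$.
\end{theorem}

For an arbitrary $f\in\HH$, we also express the derivative in (2) as an integral of an inverse resultant. We identify this integral with an intersection number only for $f=\mathbf 1$, where we quote the formula of Howard and Li. One consequence is an expression for $I(\beta)$ in modified Hall--Littlewood polynomials (Corollary \ref{cor:HL}).

Our proof of (2) uses a generating function from Ram's solution \cite{Ram} of the subspace profile problem of Bender, Coley, Robbins and Rumsey \cite{BCRR}. Ram writes a count of subspaces that need not be invariant as a linear functional of the generating function for invariant flags, which is a symmetric function. He then determines the functional from a triangular test family, made of products of one-row $q$-Whittaker functions. In our setting $O(\alpha,\mathbf 1,s)$ is, up to a monomial factor, a sum of invariant flag generating functions in two variables. Their symmetry makes each of them vanish at $s=0$ in case (2). We extend this symmetry to all $f$ with a triangular test family. M\"obius inversion with random vectors, in the manner of \cite{BCRR}, then computes the derivative. Statement (1) is likewise linear in a flag generating function, and we test it on products of one-row Hall--Littlewood functions.

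To produce these products we show that the Fourier transform preserves matching. The global argument for this follows Waldspurger \cite{Wal} and C.~Zhang \cite{Zh}, who treated Lie algebras and the infinitesimal Guo--Jacquet spaces respectively. The idea of deducing a fundamental lemma from such a statement is due to Beuzart-Plessis \cite{BP}. What makes it work here is that $\MM_{2n}(F)$ is also the matrix space $\MM_n(K_1K_2)$, so a single Fourier transform acts on two different Hecke algebras.

Section \ref{sec:orbits} introduces coordinates on pairs of embeddings. Section \ref{sec:flags} proves the symmetry of the flag polynomials, and Section \ref{sec:profiles} uses it to compute their derivatives. The Fourier transform is treated in Section \ref{sec:fourier}. The two parts of Theorem \ref{thm:main} are proved in Sections \ref{sec:hecke} and \ref{sec:LT}.

\section{Invariants of pairs of embeddings}\label{sec:orbits}

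In this section $F$ is any field and $K_1,K_2$ are any quadratic \'etale $F$-algebras. Let $K_3\subset K_1\otimes K_2$ be the subalgebra fixed by the product of the two conjugations. Choose a generator $\zeta$ of $K_3$, with characteristic polynomial $D(T)=T^2-\tau T+\nu$.

We treat two situations together. On the \emph{first side} $(K',K'')=(K_1,K_2)$, and on the \emph{second side} $(K',K'')=(K_0,K_3)$. Put $E=K'\otimes K''$. On the second side $E=K_3\times K_3$, and we regard $\zeta$ as the element $(\zeta,\tau-\zeta)$ of $E$. A bar denotes the automorphism of $E$ that conjugates $K'$ and fixes $K''$. On both sides $E=K'\oplus\zeta K'$ and $\bar\zeta=\tau-\zeta$.

The group $G=\GL_n(K')\times\GL_n(K'')$ acts on $\VV=\MM_n(E)$ by $gx=g''xg'^{-1}$. Sending $x$ to the map $y\mapsto xy+\bar x\bar y$ gives an equivariant isomorphism
\begin{equation}\label{eq:two}
\VV=\MM_n(E)\cong\mathrm{Hom}_F(K'^n,K''^n).
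\end{equation}
We call $x\in\GL_n(E)$ \emph{regular} if
\begin{equation}\label{eq:ah}
x^{-1}\bar x=(\zeta-a)h
\end{equation}
with $h\in\GL_n(K')$ and with $a\in\MM_n(K')$ having separable characteristic polynomial $\chi_x$. A monic polynomial of degree $n$ over $F$ is \emph{regular} if it is separable and prime to $D$.

\begin{lemma}\label{lem:orbits}
If $x$ is regular, then so is $\chi_x$. Conversely, let $\chi$ be regular and let $w$ be the class of $T$ in $L=F[T]/(\chi)$. If $D(w)$ is a norm from $K'\otimes L$, the regular $x$ with $\chi_x=\chi$ form one orbit, with stabilizer $L^\times$. Otherwise there are none.
\end{lemma}
\begin{proof}
By Hilbert's Theorem 90, the map $x\mapsto x^{-1}\bar x$ identifies the coset space $\GL_n(K'')\backslash\GL_n(E)$ with $\{y:y\bar y=1\}$. Since $(\zeta-a)(\bar\zeta-a)=D(a)$, the equation $y\bar y=1$ for $y=(\zeta-a)h$ says that
\[
h\bar a=ah,\qquad h\bar h=D(a)^{-1}.
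\]
Hence $\chi_x$ lies in $F[T]$ and is prime to $D$. The group acts by $(a,h)\mapsto(g'ag'^{-1},g'h\bar g'^{-1})$, so we may take $a$ to be the companion matrix of $\chi$. Then $h$ is an element of $K'\otimes L$ of norm $D(w)^{-1}$. A second application of Theorem 90 shows that all such $h$ are equivalent, and the stabilizer is given by $g'\in L^\times$.
\end{proof}

Every regular $\chi$ occurs on the second side. Those that occur on the first side are said to be of \emph{norm type}. If $K_1$ is split, the two sides are isomorphic.

By \eqref{eq:two}, a regular $x$ puts actions of $K'$ and $K''$ on a single $F$-vector space, and so defines a pair of embeddings. On the second side write $x=(x_1,x_2)$, and let $a,h\in\MM_n(F)$ denote the first components in \eqref{eq:ah}, so that $x_2=x_1(\zeta-a)h$. The pair is then the space $K_3^n$ with the splitting
\begin{equation}\label{eq:split}
K_3^n=F^n\oplus(\zeta-a)F^n .
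\end{equation}
The invariant of Howard and Li is the characteristic polynomial of $(a-\bar\zeta)/(\zeta-\bar\zeta)$. Indeed, over a splitting field their element $\mathbf s$ is $(e'+e''-1)^2$ for idempotents $e'$ and $e''$ of the two algebras, and this acts on the image of $e'$ as $e'e''e'$. The same description holds on the first side by extension of scalars. Thus regular orbits are conjugacy classes of regular semisimple pairs, and two pairs match exactly when their polynomials $\chi$ agree.

Over a splitting field, $x$ has four components $x_{ij}$, indexed by the embeddings of $K'$ and $K''$. Let $\zeta_1,\zeta_2$ be the components of $\zeta$ with indices $11$ and $12$. Then \eqref{eq:ah} gives
\begin{equation}\label{eq:cross}
x_{11}^{-1}x_{21}x_{22}^{-1}x_{12}=(\zeta_1-a)(\zeta_2-a)^{-1}.
\end{equation}
So $\chi_x$ records the conjugacy class of this cross-ratio.

\section{Generating function for flags of invariant lattices}\label{sec:flags}

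In this section and the next we return to the fields of the introduction and take $\zeta$ to be a uniformizer of $K_3$. Put $V=K_3^n$. Additive Haar measures give standard lattices volume $1$, and $\deg\Lambda=\log_q\vol\Lambda$. Let $\kappa=\prod_{i=1}^n(1-q^{-i})$. The measure $d^\times g=\kappa^{-1}|\det g|^{-n}dg$ gives $\GL_n(\OO)$ volume $1$. For a lattice $A_0\subset F^n$, integration over $\MM_n(\OO)$ and duality give
\begin{equation}\label{eq:zeta}
\sum_{A\subseteq A_0}q^{-n[A_0:A]}=\sum_{A\supseteq A_0}q^{-n[A:A_0]}=\kappa^{-1}.
\end{equation}
The number of terms of index $i$ in either sum is ${n+i-1\brack i}_q\leq\kappa^{-1}q^{(n-1)i}$.

The \emph{type} of an $\OO$-lattice $\Lambda\subset V$ is the partition $\lambda$ defined by
\[
\Lambda/(\Lambda\cap\zeta^{-1}\Lambda)\cong\OO_3\Lambda/\Lambda\cong\textstyle\bigoplus_i\OO/\pi^{\lambda_i}.
\]
It can be read from the elementary divisors of the matrix of $\zeta$ in a basis of $\Lambda$. Since $\Lambda$ contains an $\OO_3$-basis of $\OO_3\Lambda$, it is $\GL_n(K_3)$-equivalent to $\bigoplus_{i=1}^n(\OO+\pi^{\lambda_i}\zeta\OO)$. Types therefore classify the orbits of $\GL_n(K_3)$ on lattices.

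A function $\phi$ on lattices in $V$ is \emph{admissible} if it depends only on the type and is supported on finitely many types. We always write $\psi(\Lambda)=(-1)^{\deg\Lambda}\phi(\Lambda)$. For $a\in\MM_n(F)$ and lattices $A,B\subset F^n$, put
\[
\Lambda_a(A,B)=A\oplus(\zeta-a)B,\qquad\delta(a)=\val\det D(a).
\]
This lattice has degree $\deg A+\deg B$.

\begin{definition}
For $\det D(a)\neq0$, the \emph{flag polynomial} of $a$ with respect to $\phi$ is
\[
\omega_a^\phi(t)=\sum_B\phi(\Lambda_a(\OO^n,B))\,t^{\deg B}.
\]
\end{definition}

If $B=c^{-1}\OO^n$, the matrix of $\zeta$ on $\Lambda_a(\OO^n,B)$ is
\begin{equation}\label{eq:Z}
Z(a,c)=\begin{pmatrix}a&-D(a)c^{-1}\\ c&\tau-cac^{-1}\end{pmatrix}.
\end{equation}
Its entries are bounded on the support of $\phi$. Hence $\omega^\phi_a$ is a Laurent polynomial, is locally constant in $a$, and vanishes for $a$ outside a bounded set.

\begin{example}\label{eg:unit}
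Let $\phi$ be the indicator of the $\OO_3$-stable lattices. By \eqref{eq:Z}, the sum is empty unless $a$ is integral. It then runs over the $a$-stable $B$ with $\OO^n\subseteq B\subseteq D(a)^{-1}\OO^n$. These correspond to the submodules of the cokernel of $D(a)$, which is a finite module over $\OO[T]/(D)\cong\OO_3$. If this module has type $\lambda$, then $\omega_a^\phi(t)=\tilde H_\lambda(t,1;q)$. This modified Hall--Littlewood polynomial is the invariant flag generating function of \cite{Ram} in two variables.
\end{example}

In this example the flag polynomial is palindromic because the lattice of submodules is self-dual. The same symmetry holds for every $\phi$.

\begin{theorem}\label{thm:sym}
For every admissible $\phi$, we have $\omega_a^\phi(t)=t^{\delta(a)}\omega_a^\phi(t^{-1})$. Moreover, $\omega_a^{|\phi|}(1)$ is an integrable function of $a$.
\end{theorem}
\begin{proof}
The flag polynomial is the integral of $t^{\val\det c}$ against $d^\times c$, weighted by the value of $\phi$ on the type of $Z(a,c)$. Transposition preserves elementary divisors, and $Z(a,c)^\tp=Z(a^\tp,-c^{-\tp}D(a^\tp))$. Therefore
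\[
\omega^\phi_{a^\tp}(t)=t^{\delta(a)}\omega_a^\phi(t^{-1}).
\]
It remains to prove that $\omega^\phi_{a^\tp}=\omega^\phi_a$, and it is enough to do so at $t=q^{-k}$ for each integer $k\geq0$. This identity is linear in $\phi$. We verify it on a triangular family that depends on $k$.

Fix a lattice $\Lambda^+\subset K_3^{n+k}$ whose type $\lambda$ has at most $n$ parts. Choose an $\OO$-basis of $\Lambda^+$ uniformly at random, and let $a$ be the upper left $n\times n$ block of the matrix of $\zeta$. The transpose of that matrix also defines a lattice of type $\lambda$, so the two matrices are conjugate over $\OO$. Hence $a$ and $a^\tp$ have the same distribution. We now compute it.

The first $n$ basis vectors define a $K_3$-linear map $j:V\to K_3^{n+k}$, which is almost surely injective. Put $\Lambda=j^{-1}\Lambda^+$. The law of $j$ is a multiple of Haar measure on the set where $\Lambda\cap F^n=\OO^n$. By equivariance under $\GL_n(K_3)$, every lattice $\Lambda\subset V$ satisfies
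\[
\vol\{j:j^{-1}\Lambda^+=\Lambda\}=q^{-(n+k)\deg\Lambda}\,\phi_{\lambda,k}(\Lambda),
\]
where $\phi_{\lambda,k}$ depends only on the type.

Given $j$, projection along the remaining basis vectors is a uniformly random retraction of $\Lambda^+$ onto $\OO^n$. Since $\Lambda$ is a direct summand of $\Lambda^+$, the restriction to $\Lambda$ is also uniform. Its kernel is $(\zeta-a)B$, where $B$ is the image of $\Lambda$ in $V/F^n\cong F^n$. Thus $\Lambda=\Lambda_a(\OO^n,B)$, and $a$ is uniform in a coset of $\mathrm{Hom}(B,\OO^n)$. That coset has volume $q^{-n\deg B}$. The density of $a$ is therefore a positive multiple of
\[
\sum_B\phi_{\lambda,k}(\Lambda_a(\OO^n,B))\,q^{-k\deg B}=\omega_a^{\phi_{\lambda,k}}(q^{-k}).
\]
This function is locally constant, so it is invariant under transposition at every point.

The map $j$ embeds $\Lambda/(\Lambda\cap\zeta^{-1}\Lambda)$ in the corresponding quotient of $\Lambda^+$. So $\phi_{\lambda,k}$ is supported on types contained in $\lambda$. It is positive on the type $\lambda$, because $\Lambda^+$ is then isomorphic to $\Lambda\oplus\OO_3^k$ and the condition on $j$ is open. For fixed $k$, the $\phi_{\lambda,k}$ thus form a basis of the admissible functions, which proves the symmetry. The case $k=0$ proves the integrability.
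\end{proof}

\begin{corollary}\label{cor:margins}
Suppose that $\delta(a)$ is odd. Then $\sum_B\psi(\Lambda_a(A,B))=0$ for each $A$, and $\sum_A\psi(\Lambda_a(A,B))=0$ for each $B$.
\end{corollary}
\begin{proof}
The function $\psi$ is invariant under $\GL_n(F)$. For $A=g\OO^n$, the first sum is therefore $\omega^\phi_{g^{-1}ag}(-1)$, which vanishes by the theorem. Let $z_a:V\to V$ be coordinatewise conjugation followed by multiplication by $\zeta-a$. It preserves types and lowers degrees by $\delta(a)$, so $\psi(z_a\Lambda)=-\psi(\Lambda)$. As $z_a\Lambda_a(A,B)=\Lambda_a(D(a)B,A)$, the second sum reduces to the first.
\end{proof}

\section{Lattice profiles and inverse resultants}\label{sec:profiles}

Fix an admissible $\phi$ and a matrix $w\in\MM_n(\OO)$ such that $\delta(w)$ is odd and the characteristic polynomial $P$ of $w$ is irreducible and separable. Put $L=F[w]$. The notation $\sum_{X/\pi}$ indicates a sum over homothety classes, where the members of a pair are scaled together.

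\begin{theorem}\label{thm:res}
We have
\begin{equation}\label{eq:res}
\frac1\kappa\int_{\MM_n(F)}\frac{\omega_a^\phi(-1)}{|\det P(a)|}\,da
=-\frac1n\sum_{(A,B)/\pi}\psi(\Lambda_w(A,B))\,(\deg B-\deg A).
\end{equation}
\end{theorem}

The following observation will be used twice. Let $\ell_1,\ell_2$ be functions of lattices in $F^n$ with
\begin{equation}\label{eq:ell}
\ell_1(\pi A)=\ell_1(A)+1,\qquad\ell_2(\pi B)=\ell_2(B)-1.
\end{equation}
Then $\ell_1+\deg/n$ and $\ell_2-\deg/n$ are invariant under homothety. Let $m(A,B)$ be a homothety invariant weight whose sums over $A$ and over $B$ all vanish. Provided the sums converge absolutely, every constant $M$ satisfies
\begin{equation}\label{eq:flux}
\sum_{(A,B)/\pi}m(A,B)\big(M+\ell_1(A)+\ell_2(B)\big)=\frac1n\sum_{(A,B)/\pi}m(A,B)(\deg B-\deg A).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:res}]
An order in the field $L$ stabilizes only finitely many homothety classes of lattices in $F^n$. By \eqref{eq:Z}, the sum in \eqref{eq:res} is therefore finite.

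The map $g\mapsto wg-ga$ on $\MM_n(F)$ has determinant $\pm\det P(a)$. This vanishes only when $a$ is conjugate to $w$. Choose $Y$ uniformly in $\mathrm{Hom}(B,\OO^n)$, and let $\rho_M(a,B)$ be the probability that the solution of $wg-ga=Y$ lies in $\pi^{-M}\MM_n(\OO)$. Define
\begin{equation}\label{eq:IM}
I_M=\frac1\kappa\int_{\MM_n(F)}\sum_B\psi(\Lambda_a(\OO^n,B))\,\frac{\rho_M(a,B)}{|\det P(a)|}\,da.
\end{equation}
We show here that $I_M$ converges absolutely and that, as $M\to\infty$, it tends to the left side of \eqref{eq:res} minus the right side. Proposition \ref{prop:zero} below shows that the limit is $0$.

Let $U$ be the set of conjugates of the matrices $w-\xi$ with $\xi\in\pi^N\OO_L$, where $N$ is fixed and large. This is an open neighbourhood of the class of $w$, and $\delta$ is odd on it. Hence $\omega_a^\phi(-1)=0$ on $U$. Outside $U$, the function $|\det P(a)|^{-1}$ is bounded on bounded sets, and $\rho_M\to1$. By Theorem \ref{thm:sym} and dominated convergence, the part of $I_M$ outside $U$ tends to the left side of \eqref{eq:res}.

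On $U$, write $a=y^{-1}(w-\xi)y$ with $y\in L^\times\backslash\GL_n(F)$. For large $N$ this parametrization is injective, its Jacobian is $|\mathrm{disc}\,P|$, and
\[
|\det P(a)|=|\mathrm{disc}\,P|\,|\Nm_{L/F}\xi|.
\]
Also $\psi(\Lambda_{w-\xi}(A,B))=\psi(\Lambda_w(A,B))$ for all $A,B$, since both functions are supported on one finite set of homothety classes. Normalize Haar measure on $L^\times$ by $\vol(L^\times/\pi^{\mathbb Z})=1$. With $A=y\OO^n$, the part of $I_M$ over $U$ becomes
\[
\sum_{(A,B)/\pi}\psi(\Lambda_w(A,B))\int_{\pi^N\OO_L}\mathbb P\big(gA\subseteq\pi^{-M}\OO^n\big)\,d^\times\xi,
\]
where $[w,g]+g\xi=Y$ and $Y$ is uniform in $\mathrm{Hom}(B,\OO^n)$.

This equation respects the decomposition $\MM_n(F)=L\oplus[w,\MM_n(F)]$. The first component of $g$ is $\xi^{-1}Y_L$, where $Y_L$ is the first component of $Y$. The second component is bounded independently of $\xi$ and $Y$. For large $M$, the inner integral is thus the expected volume of
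\[
\{u\in L^\times:\ uA\subseteq\pi^{-M}\OO^n,\ \val u\leq\val Y_L-N\},
\]
where $\val$ is extended to $L$ with $\val\pi=1$. Since $\val Y_L$ is bounded below, this volume equals $M+\ell_1(A)+\val Y_L$ for large $M$, with $\ell_1$ independent of $M$ and $Y$. Put $\ell_2(B)=\mathbb E(\val Y_L)$, which is finite. Then \eqref{eq:ell} holds. By Corollary \ref{cor:margins} and \eqref{eq:flux}, the part of $I_M$ over $U$ is the negative of the right side of \eqref{eq:res}.
\end{proof}

It remains to show that $I_M\to0$. For this we count lattices that do not split along \eqref{eq:split}. Let $p$ be the projection of $V$ onto $F^n$ along $(\zeta-w)F^n$. For a lattice $\Lambda\subset V$, put
\[
R(\Lambda)=\Lambda\cap F^n,\qquad S(\Lambda)=p\Lambda,\qquad d(\Lambda)=[S(\Lambda):R(\Lambda)].
\]
Then $d(\Lambda)$ is the index of the largest $p$-stable sublattice of $\Lambda$. It is also the index of $\Lambda$ in the smallest $p$-stable lattice that contains it.

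\begin{lemma}\label{lem:profile}
Given a finite set of types, there is a constant $C$ with the following property. The lattices of these types with $d(\Lambda)\leq d$ form at most $C(d+1)^Cq^{(n-1)d}$ homothety classes. Each class has a member between $\pi^{C(d+1)}\OO_3^n$ and $\OO_3^n$.
\end{lemma}
\begin{proof}
The map $\Lambda\mapsto\OO_3\Lambda$ has bounded fibres and changes $d(\Lambda)$ by a bounded amount. So we may assume that $\Lambda$ is $\zeta$-stable. Let $\xi_j=p$ for odd $j$ and $\xi_j=\zeta$ for even $j$, and define
\[
\Lambda^0=\Lambda,\qquad\Lambda^j=\Lambda^{j-1}+\xi_j\Lambda^{j-1},\qquad\mu_j=[\Lambda^j:\Lambda^{j-1}].
\]
We call $\mu$ the \emph{profile} of $\Lambda$. Note that $\mu_1=d(\Lambda)$.

The lattices stable under both $p$ and $\zeta$ are the $\Lambda_w(A,B)$ with $A,B$ stable under $w$ and $A\subseteq B\subseteq D(w)^{-1}A$. They exist, and they form finitely many homothety classes. In particular the ring generated by $p$ and $\zeta$ is a finite $\OO$-module. Hence $\Lambda^N$ is stable under both, for some $N$ independent of $\Lambda$.

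The lattice $\Lambda^{j-1}$ is $\xi_{j+1}$-stable. It therefore lies in the largest $\xi_{j+1}$-stable sublattice of $\Lambda^j$, whose index in $\Lambda^j$ is $\mu_{j+1}$. Thus $\Lambda^{j-1}$ has index $i=\mu_j-\mu_{j+1}$ in that sublattice, and $\mu$ is a partition. Given $\Lambda^j$ and $\mu$, there are at most $\kappa^{-2}(i+1)q^{(n-1)i}$ choices for $\Lambda^{j-1}$. Multiplying over $j$ and summing over the at most $(d+1)^N$ profiles gives the first assertion. The second follows from $[\Lambda^N:\Lambda]\leq Nd$.
\end{proof}

Define
\[
\tilde\psi(\Lambda)=\sum_{\Lambda\subseteq\Lambda'\subseteq\pi^{-1}\Lambda}(-1)^jq^{\binom j2-nj}\,\psi(\Lambda'),\qquad j=[\Lambda':\Lambda].
\]
The function $(-1)^{\deg}\tilde\psi$ is admissible. A given lattice has $O(q^{(n-1)i})$ overlattices of index $i$ and bounded type. M\"obius inversion is therefore justified by absolute convergence, and gives
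\begin{equation}\label{eq:mobius}
\psi(\Lambda)=\sum_{\Lambda'\supseteq\Lambda}q^{-n[\Lambda':\Lambda]}\,\tilde\psi(\Lambda').
\end{equation}
Put $m(\Lambda)=q^{-nd(\Lambda)}\tilde\psi(\Lambda)$. By Lemma \ref{lem:profile},
\begin{equation}\label{eq:summable}
\sum_{\Lambda/\pi}|m(\Lambda)|\,(d(\Lambda)+1)<\infty.
\end{equation}

\begin{lemma}\label{lem:m}
The sum of $m(\Lambda)$ over all $\Lambda$ with a given $R(\Lambda)$ is zero. The same holds with $S$ in place of $R$. Moreover, $\sum_{\Lambda/\pi}m(\Lambda)d(\Lambda)=0$.
\end{lemma}
\begin{proof}
Insert \eqref{eq:mobius} into Corollary \ref{cor:margins} and sum over $B$ with \eqref{eq:zeta}. For every $A$ we get
\[
0=\sum_B\psi(\Lambda_w(A,B))=\frac1\kappa\sum_{\Lambda:\,R(\Lambda)\supseteq A}q^{-n[R(\Lambda):A]}\,m(\Lambda).
\]
Each homothety class contributes a geometric series, so the sum converges absolutely by \eqref{eq:summable}. M\"obius inversion in $A$ proves the first assertion.

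Next put $\psi'(\Lambda)=\sum_{\Lambda'\subseteq\Lambda}q^{-n[\Lambda:\Lambda']}\tilde\psi(\Lambda')$. In the same way, and again with absolute convergence,
\[
\sum_B\psi'(\Lambda_w(A,B))=\frac1\kappa\sum_{\Lambda:\,S(\Lambda)\subseteq A}q^{-n[A:S(\Lambda)]}\,m(\Lambda).
\]
The function $(-1)^{\deg}\psi'$ depends only on the type. Applying Corollary \ref{cor:margins} to one type at a time shows that the left side is zero. Inversion proves the second assertion.

Finally, $z_w$ exchanges the two summands $F^n$ and $(\zeta-w)F^n$. It therefore preserves $d$, and it changes the sign of $\tilde\psi$. This proves the last assertion.
\end{proof}

\begin{proposition}\label{prop:zero}
The integral $I_M$ in \eqref{eq:IM} tends to $0$ as $M\to\infty$.
\end{proposition}
\begin{proof}
For $B=h\OO^n$ we have
\[
\frac{\rho_M(a,B)}{|\det P(a)|}=|\det h|^n\,\vol\{g\in\pi^{-M}\MM_n(\OO):\ (wg-ga)h\in\MM_n(\OO)\}.
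\]
Thus $I_M$ is an integral over $a$, $h$ and $g$. Replace $a$ by $X=(wg-ga)h$, so that $da=|\det gh|^{-n}dX$. The element $g$ preserves $\psi$, and
\[
g\Lambda_a(\OO^n,B)=g\OO^n+\big((\zeta-w)gh+X\big)\OO^n.
\]
Writing $A=g\OO^n$ and renaming $gh$ as $h$, we find
\[
I_M=\sum_{A\subseteq\pi^{-M}\OO^n}\int_{\GL_n(F)}\int_{\MM_n(\OO)}\psi\big(A+((\zeta-w)h+X)\OO^n\big)\,dX\,d^\times h.
\]
The lattice in the integrand has volume $\vol(A)|\det h|$. When we insert \eqref{eq:mobius}, the resulting factor $|\det h|^n$ turns $d^\times h$ into $\kappa^{-1}dh$. The term indexed by a lattice $\Lambda$ is then
\[
\frac{\tilde\psi(\Lambda)}\kappa\sum_{A\subseteq R(\Lambda)\cap\pi^{-M}\OO^n}\vol(A)^n\;\cdot\;\mathbb P(py_1,\ldots,py_n\in\OO^n),
\]
where the $y_i$ are independent uniform vectors of $\Lambda$. Put
\[
c_1(R)=\Big(\frac{\vol(R\cap\OO^n)}{\vol R}\Big)^n,\qquad c_2(S)=\vol(S\cap\OO^n)^n.
\]
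Using \eqref{eq:zeta} and collecting homothety classes, we obtain
\begin{equation}\label{eq:unfolded}
\kappa^2I_M=\sum_{\Lambda/\pi}m(\Lambda)\sum_{i\in\mathbb Z}c_1(\pi^{M+i}R(\Lambda))\,c_2(\pi^iS(\Lambda)).
\end{equation}

The factor $c_1(\pi^iR)$ equals $1$ for large $i$ and decays geometrically as $i\to-\infty$. The factor $c_2(\pi^iS)$ behaves in the opposite way. By Lemma \ref{lem:profile}, the inner sum is $O(M+d(\Lambda)+1)$. So \eqref{eq:summable} justifies the rearrangements above. Define
\[
\ell_1(R)=\sum_i\big(c_1(\pi^iR)-1_{i\geq0}\big),\qquad\ell_2(S)=\sum_i\big(c_2(\pi^iS)-1_{i<0}\big).
\]
These satisfy \eqref{eq:ell}, and they are $O(d(\Lambda)+1)$ on the representatives of Lemma \ref{lem:profile}. Since $c_1c_2=c_1+c_2-1+(1-c_1)(1-c_2)$, the inner sum in \eqref{eq:unfolded} is
\[
M+\ell_1(R(\Lambda))+\ell_2(S(\Lambda))+\varepsilon_M(\Lambda).
\]
The error $\varepsilon_M(\Lambda)$ is $O(d(\Lambda)+1)$ uniformly in $M\geq0$, and for each $\Lambda$ it vanishes when $M$ is large. Its total contribution therefore tends to $0$. By Lemma \ref{lem:m} and \eqref{eq:flux}, the other terms contribute $\frac1n\sum_{\Lambda/\pi}m(\Lambda)d(\Lambda)=0$.
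\end{proof}

\section{Matching functions and Fourier transforms}\label{sec:fourier}

Let $F$ be a nonarchimedean local field, and for the moment let $K_1,K_2$ be arbitrary quadratic \'etale algebras. Let $\eta$ be the character of $F^\times$ attached to $K_1$. Put $\epsilon(x)=1$ on the first side and $\epsilon(x)=\eta(\Nm_{K_3/F}\det x_1)$ on the second. On both sides put $e(x)=\val\Nm_{E/F}\det x$.

\begin{definition}
For $\Phi\in C_c^\infty(\VV)$ and a regular $x$ with $\chi_x=\chi$, let
\[
\Orb(\chi,\Phi)=\int_{G/L^\times}\epsilon(gx)\,\Phi(gx)\,u^{e(gx)}\,dg\ \in\ \mathbb C((u)),
\]
where maximal compact subgroups have volume $1$. If no such $x$ exists, set $\Orb(\chi,\Phi)=0$. Functions $\Phi_1,\Phi_2$ on the two sides \emph{match} if $\Orb(\chi,\Phi_1)=\Orb(\chi,\Phi_2)$ for all regular $\chi$.
\end{definition}

Fixing $\chi$ and $e$ cuts out a closed subset of $\VV$. Each coefficient of the series is therefore an integral over a compact set, and it is locally constant in $\chi$. Matching does not depend on the choice of $\zeta$. It is preserved by dilation by $F^\times$ and by restriction to a fixed value of $e$.

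We need some notation for the spherical Hecke algebra of $\GL_N$ over a local field with residue field of size $Q$. This algebra is graded by the valuation of the determinant. Let $\mathbf h_d$ be the indicator of the integral matrices of degree $d$, and let $\mathbf h(u)=\sum_d\mathbf h_du^d$. Let $\mathbf z$ be the indicator of the coset of a scalar uniformizer, and put $f^\vee(g)=f(g^{-1})$. The algebra is generated by the $\mathbf h_d$ and $\mathbf z^{-1}$, and the Satake transform of $\mathbf h_d$ is $Q^{d(N-1)/2}h_d$ \cite[Ch.~V]{Mac}. A product $\mathbf h_{\lambda_1}\mathbf h_{\lambda_2}\cdots$, evaluated at $\Lambda\supseteq\Lambda'$, is the coefficient of $m_\lambda$ in the flag generating function of $\Lambda/\Lambda'$.

\begin{lemma}\label{lem:unram}
If neither $K_1$ nor $K_2$ is ramified, then the indicators of $\MM_n(\OO_E)$ on the two sides match.
\end{lemma}
\begin{proof}
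If $K_1$ is split, the two sides are isomorphic and $\epsilon=1$. If $K_2$ is split, then $K_3\cong K_1$ and again $\epsilon=1$. In this case transposition identifies the two sides. It replaces $x_{ij}$ by $x_{ji}^\tp$, so it preserves the class of \eqref{eq:cross}.

Suppose that $K_1=K_2=K$ is a field, with conjugation $\sigma$. Then $K_3$ is split. Let $\gamma\in\GL_n(F)$ represent the class of \eqref{eq:cross}. On the second side take $x_{11}=x_{21}=x_{22}=1$ and $x_{12}=\gamma$. The integral counts chains of $\OO$-lattices
\[
A_1\subseteq B_1\supseteq A_2\subseteq B_2\supseteq\gamma A_1,
\]
and the four indices are marked by $-u,u,u,-u$. It is the orbital integral at $\gamma$ of $\mathbf h^\vee(-u)\mathbf h(u)\mathbf h^\vee(u)\mathbf h(-u)$.

On the first side $x_{22}=\sigma(x_{11})$ and $x_{12}=\sigma(x_{21})$. Take $x_{11}=1$ and $x_{21}=b$, so that the cross-ratio is $b\sigma(b)$. The integral counts chains of $\OO_K$-lattices $A\subseteq B\supseteq b\sigma(A)$. It is the twisted orbital integral at $b$ of $\mathbf h_K^\vee(u^2)\mathbf h_K(u^2)$. Comparing Satake transforms, we see that the base change homomorphism sends this series to the previous one.

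The base change fundamental lemma says that the orbital integral of the image of a spherical function at a regular semisimple $\gamma$ equals the twisted orbital integral at $b$ when $\gamma$ is conjugate to $b\sigma(b)$, and is zero when $\gamma$ is not a norm. See \cite[Ch.~1, Thm.~4.5]{AC}, and \cite{HeLe} for positive characteristic. This proves the lemma.
\end{proof}

From now on $K_1,K_2$ are as in the introduction and $\zeta$ is a uniformizer of $K_3$. On both sides $\OO_E=\OO_{K'}[\zeta]$, and \eqref{eq:two} identifies $\MM_n(\OO_E)$ with $\MM_{2n}(\OO)$. Write $\det_Fx$ for the determinant of the resulting $2n\times2n$ matrix. Then
\begin{equation}\label{eq:degrees}
e(x)=2\val{\det}_Fx+\delta(a).
\end{equation}
On the second side this follows from $x_2=x_1(\zeta-a)h$. It holds on the first side because the two sides become isomorphic over $\OO_1$.

The next lemma is a descent argument of the kind used by Kottwitz \cite{Kot} for unit elements. Related double cosets for a biquadratic extension appear in Getz and Wambach \cite{GW}.

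\begin{lemma}\label{lem:seed}
The indicators of $\GL_n(\OO_E)$ on the two sides match, and their orbital integrals are not all zero.
\end{lemma}
\begin{proof}
Take $a\in\MM_n(F)$ and $h\in K'\otimes L$ as in the proof of Lemma \ref{lem:orbits}. Since $\OO_E$ is \'etale over $\OO_{K''}$, the integral counts the $\OO_{K'}$-lattices $\Lambda\subset K'^n$ for which $x\Lambda\OO_E$ is stable under the bar. This condition reads $(\zeta-a)h\bar\Lambda\OO_E=\Lambda\OO_E$. As $\zeta$ lies in the radical of $\OO_E$, it is equivalent to
\[
ah\bar\Lambda=\Lambda\quad\text{and}\quad a^{-1}\Lambda\subseteq\Lambda.
\]
So both integrals vanish unless $a$ is invertible and $R=\OO[a^{-1}]$ is an order.

In that case $a^2D(a)^{-1}$ lies in $1+\pi R$. By Hensel's lemma it equals $r\bar r$ for a unit $r$ of $\OO_{K'}\otimes R$. Hence the orbit exists on both sides, and we may take $h=a^{-1}r$. The conditions now say that $\Lambda$ is $R$-stable and $\bar\Lambda=\Lambda$. On either side, the integral is therefore the weighted number of $R$-stable lattices in $F^n$ modulo $L^\times$. This number is positive.
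\end{proof}

Fix an additive character $\mathbf e$ of $F$ with conductor $\OO$, and a generator $\mathfrak d$ of the different of $K''$. Let $\FF$ be the Fourier transform on $\VV$ with kernel
\[
\mathbf e\big(\Tr_{E/F}(\mathfrak d^{-1}\tr xy^\tp)\big).
\]
The lattice $\MM_n(\OO_E)$ is self-dual, and $\FF$ is the standard transform on $\MM_n(E)$. The bilinear form is also the tensor product of unimodular forms on $\OO_{K'}^n$ and $\OO_{K''}^n$. Hence $\FF$ agrees with the standard transform on $\MM_{2n}(F)$ for functions that are bi-invariant under $\GL_{2n}(\OO)$. The following form of the Godement--Jacquet functional equation \cite{GJ} thus applies in both ways.

\begin{lemma}\label{lem:GJ}
In the Hecke algebra of $\GL_N$, define $\sum_r\mathbf g_ru^r=\mathbf h(u)/\mathbf h(Qu)$. If $f$ is homogeneous of degree $d$, the restriction to $\GL_N$ of its standard Fourier transform is
\[
(-1)^NQ^{-N(N+1)/2-Nd}\;\mathbf z^{-1}f^\vee\sum_{r\geq0}\mathbf g_r.
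\]
\end{lemma}
\begin{proof}
Write $f$ as a combination of translates of the unit and use $f(g^\tp)=f(g)$. This reduces the claim to the case where $f$ is the unit. Let $\mathbf t_j$ be the indicator of the integral matrices whose cokernel is a vector space of dimension $j$ over the residue field. M\"obius inversion gives $\mathbf h(u)^{-1}=\sum_j(-u)^jQ^{\binom j2}\mathbf t_j$. In particular, the unit is a sum over the corresponding sublattices $\Lambda$ of $(-1)^jQ^{\binom j2}$ times the indicator of the matrices with columns in $\Lambda$. That indicator transforms into $Q^{-Nj}$ times the one for the dual lattice. So the transform of the unit is
\[
\mathbf z^{-1}\mathbf h(1)\sum_j(-1)^jQ^{\binom j2-Nj}\,\mathbf t_{N-j}.
\]
For $i=N-j$, the exponent of $Q$ equals $\binom i2+i-N(N+1)/2$. The last sum is therefore $(-1)^NQ^{-N(N+1)/2}\mathbf h(Q)^{-1}$, as required.
\end{proof}

Dilating the argument of a function by the inverse of a uniformizer of $K''$ multiplies $\Orb$ by $u^{2n}$ on the first side and by $(-1)^nu^{2n}$ on the second. For the indicator of $\GL_n(\OO_E)$, the constant in Lemma \ref{lem:GJ} is $(-1)^nq^{-n(n+1)}$ on the first side and $q^{-n(n+1)}$ on the second. The signs cancel. Consequently, if the integrals in Lemma \ref{lem:seed} are nonzero at $\chi$, then
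\begin{equation}\label{eq:lead}
\Orb(\chi,\FF1_{\GL_n(\OO_E)})\ \text{has the same nonzero lowest term on both sides.}
\end{equation}

\begin{theorem}\label{thm:fourier}
If $\Phi_1$ and $\Phi_2$ match, then so do $\FF\Phi_1$ and $\FF\Phi_2$.
\end{theorem}
\begin{proof}
\emph{Global data.} Choose a global field $k_0$ and a place $v_0$ with completion $F$. Choose separable quadratic extensions $\mathcal K_1,\mathcal K_2$ of $k_0$ with completions $K_1,K_2$ at $v_0$, and a global generator $\zeta$. Fix two finite places $v_1,v_2$ that split in both extensions. Let $\Sigma$ be a finite set of places, disjoint from $\{v_0,v_1,v_2\}$, that contains the archimedean places and all ramified places other than $v_0$.

By weak approximation and Krasner's lemma, there is a separable quartic field extension $k/k_0$ in which $v_0,v_1,v_2$ split completely and which is isomorphic to $\mathcal K_1\otimes\mathcal K_2$ at each place of $\Sigma$. Extend scalars to $k$. Let $\mathcal S$ be the set of four places above $v_0$, and write $v_1,v_2$ again for one place above each. Both quadratic algebras are now unramified outside $\mathcal S$ and split at the archimedean places.

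At $v_2$, fix a nonzero $\Phi_{v_2}\geq0$ supported on regular elements with irreducible $\chi_x$. By the Godement--Jacquet functional equation for the trivial representation, $\int\hat\Phi_{v_2}(x)|\det_Fx|^sdx$ is not identically zero. Hence $\Orb(\chi,\hat\Phi_{v_2})\neq0$ on a nonempty open set $W$ of polynomials. Call a regular $\chi\in k[T]$ \emph{good} if it is irreducible at $v_1$, lies in $W$ at $v_2$, and is of norm type at every place outside $\mathcal S$. We claim that, for good $\chi$ and any matching pairs $(\Phi_{1,v},\Phi_{2,v})$ at the places of $\mathcal S$,
\begin{equation}\label{eq:product}
\prod_{v\in\mathcal S}\Orb_v(\chi,\FF\Phi_{1,v})=\prod_{v\in\mathcal S}\Orb_v(\chi,\FF\Phi_{2,v}).
\end{equation}

\emph{Poisson summation.} Let $\Ad$ be the adele ring of $k$. A hat denotes the self-dual Fourier transform for the form $\Tr_{E/k}\tr xy^\tp$ and a nontrivial character of $\Ad/k$. We complete the given functions to a global function $\Phi$ on each side. At $v_1$, $v_2$ and the archimedean places the two sides are isomorphic, and we use the same function on both. At $v_2$ it is the one fixed above. At $v_1$ and the archimedean places, we take $\hat\Phi_v$ to be nonnegative, smooth, supported in a compact set of regular elements, and nonzero on the orbit of $\chi$. At $v_1$ we also require $\chi_x$ to be irreducible on this support. At all other places we take the indicator of the integral matrices.

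By Lemma \ref{lem:unram}, the components of $\Phi$ match everywhere and those of $\hat\Phi$ match outside $\mathcal S$. Rational points in the support of $\Phi$ or $\hat\Phi$ are regular, with irreducible $\chi_x$.

For $g\in G(\Ad)$ put $\|g\|=|\Nm_{E/k}(\det g''/\det g')|$. By the product formula, $\epsilon(g)=\prod_v\epsilon_v(g_vx)$ is independent of the regular rational point $x$. It is a character of order at most $2$, trivial on $G(k)\Ad^\times$. For $\rho\in C_c(\mathbb R_{>0})$, set
\[
\Theta(\Phi,\rho)=\int_{G(\Ad)/G(k)\Ad^\times}\epsilon(g)\,\rho(\|g\|)\sum_{x\in\VV(k)}\Phi(gx)\,dg.
\]
We use products of the local measures, with the same archimedean measures on both sides. The integrals for $\Phi$ and $\hat\Phi$ converge absolutely by Lemma \ref{lem:conv} below. Poisson summation and the substitution $g\mapsto g^{-\tp}$ give
\[
\Theta(\Phi,\rho)=\Theta(\hat\Phi,\rho^*),\qquad\rho^*(r)=r^n\rho(1/r).
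\]

By Lemma \ref{lem:orbits} and the Hasse norm theorem, $\Theta(\Phi,\rho)$ unfolds on each side to a sum over all irreducible regular polynomials. Each term is $\vol(\Ad_L^\times/L^\times\Ad^\times)$ times the integral of $\rho$ against a measure on $\mathbb R_{>0}$. This measure is the convolution of local measures, and the one at a finite place $v$ has formal Mellin transform $\Orb_v$ with $u=q_v^{-s}$. Hence $\Theta(\Phi,\rho)$ is the same on both sides, and so is $\Theta(\hat\Phi,\rho^*)$.

By Lemma \ref{lem:conv}, only finitely many polynomials contribute to the latter. Restrict $\hat\Phi_{v_1}$ to those $x$ with $\chi_x$ close to $\chi$. This removes the other terms and leaves the term of $\chi$ unchanged. As $\rho$ is arbitrary, the two measures attached to $\chi$ and $\hat\Phi$ agree. Now let the archimedean factors tend to point masses. We find that the formal Dirichlet series $\prod_{v<\infty}\Orb_v(\chi,\hat\Phi_v)$ is the same on both sides.

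The factors outside $\mathcal S$ agree, and almost all of them are $1+O(u)$. They are nonzero because $\chi$ is good: apart from $v_2$, each is the integral of a nonnegative function over an orbit on the first side that meets its support. So they can be cancelled. At a place of $\mathcal S$, the transform $\hat\Phi_v$ is obtained from $\FF\Phi_v$ by a positive constant and a dilation by an element of $\mathfrak dF^\times$. The differents of $K_2$ and $K_3$ have the same exponent, since these fields become isomorphic over $K_1$. The effect on $\Orb_v$ is therefore the same on both sides up to a sign. The four signs are equal, and \eqref{eq:product} follows.

\emph{Separating the places.} Let $\chi_v$, for $v\in\mathcal S$, be polynomials of norm type over $F$. Weak approximation in $\VV(k)$ on the first side gives good polynomials arbitrarily close to them. Each coefficient in \eqref{eq:product} is locally constant, so \eqref{eq:product} holds with independent $\chi_v$ at the four places.

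First use the data of \eqref{eq:lead} at all four places. The two series have the same fourth power and the same lowest term, so they are equal. Next use these data at three places and arbitrary data at the fourth. After cancelling, we get $\Orb(\chi,\FF\Phi_1)=\Orb(\chi,\FF\Phi_2)$ for every $\chi$ of norm type.

Finally, take a regular polynomial over $F$ that is not of norm type. Approximate it at $v_0$ by a polynomial $\chi\in k_0[T]$ that is irreducible at $v_1$ and lies in $W$ at $v_2$. Before choosing $k$, add to $\Sigma$ the finitely many places other than $v_0$ where $\chi$ is not of norm type. Then $\chi$ is good over $k$, and \eqref{eq:product} reads $0=\Orb(\chi,\FF\Phi_2)^4$. Local constancy completes the proof.
\end{proof}

We still have to prove the convergence statement used above.

\begin{lemma}\label{lem:conv}
Let $\Phi$ be a Schwartz--Bruhat function on $\VV(\Ad)$. Consider the sum of $|\Phi(gx)|$ over all regular $x\in\VV(k)$ with irreducible $\chi_x$. It is integrable over any subset of $G(\Ad)/G(k)\Ad^\times$ on which $\log\|g\|$ is bounded. If $\Phi$ has compact support, only finitely many $G(k)$-orbits contribute on that subset.
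\end{lemma}
\begin{proof}
By reduction theory, we may take $g$ in a Siegel set and write it as an element of a fixed compact set times an element of the $k$-split diagonal torus. View $x$ as a $2n\times2n$ matrix over $k$. The diagonal element dilates the $(i,j)$ entry by an idele of norm $\exp(r_i-s_j)$. Order the bases so that $r_1\leq\cdots\leq r_{2n}$ and $s_1\leq\cdots\leq s_{2n}$. The sum $\sum_j(r_j-s_j)$ is bounded. The basis vectors with $s_j$ below a given level span a $K'$-submodule, and those with $r_i$ below a given level span a $K''$-submodule.

Let $c$ be the largest value of $r_i-s_j$ at a nonzero entry of $x$. Since $x$ is invertible, $r_j\leq s_j+c$ for all $j$. The pair of embeddings generates a quaternion algebra over the field $L$ \cite[Prop.~2.5.6]{HL}, and this algebra acts irreducibly on $k^{2n}$. So $x$ maps no proper nonzero $K'$-submodule onto a $K''$-submodule. Hence $r_{j+1}\leq s_j+c$ whenever $s_j<s_{j+1}$.

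These inequalities bound the diameter $y$ of the set of all $r_i$ and $s_j$ by $C_1c+C_2$, for constants $C_1,C_2>0$. Thus every $x$ in the sum has a nonzero entry that is dilated by at least $\exp((y-C_2)/C_1)$, while no entry is contracted by more than $\exp(y)$. The sum is therefore $O(\exp(-Ny))$ for every $N$. If $\Phi$ has compact support, the sum vanishes for large $y$. The part of the Siegel set where the diameter is at most $y$ is relatively compact modulo $\Ad^\times$, and its volume grows at most exponentially in $y$. Both assertions follow.
\end{proof}

\section{Arbitrary Hecke functions}\label{sec:hecke}

If $\mathbf h_r$ is identified with the complete symmetric function $h_r$, then $\mathbf g_r$ becomes the one-row Hall--Littlewood function $h_r[(1-Q)X]$. The relation $\mathbf h(u)=\mathbf h(Qu)\sum_r\mathbf g_ru^r$ is the triangular system
\begin{equation}\label{eq:triangular}
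(1-Q^d)\,\mathbf h_d=\sum_{r=1}^dQ^{d-r}\,\mathbf g_r\mathbf h_{d-r}\qquad(d\geq1).
\end{equation}
A linear identity that holds for all products of the $\mathbf g_r$ therefore holds for all products of the $\mathbf h_d$. We apply this once over $E$ and once over $F$.

\begin{theorem}\label{thm:FL}
Every $f\in\HH$ matches itself. In particular, $O(\alpha,f,0)=O(\beta,f)$ for all matching pairs $\alpha,\beta$ with values in $\MM_{2n}(F)$.
\end{theorem}
\begin{proof}
Consider the product of the spherical Hecke algebras of $\GL_n(E)$ on the two sides, graded by $e$. The matching pairs form a graded subspace $\mathcal M$, which contains the unit by Lemma \ref{lem:seed}.

Let $H_d$ be the pair of indicators of the integral matrices with $e(x)=d$. Its generating series $H(u)$ is $\mathbf h(u^2)$ on the first side, where $Q=q^2$. On the second side it is $\mathbf h(u)\otimes\mathbf h(u)$, where $Q=q$. Define $\sum_r\Gamma_ru^r=H(u)/H(qu)$, and let $Z$ be the pair $((-1)^n\mathbf z,\ \mathbf z\otimes\mathbf z)$. By the discussion preceding \eqref{eq:lead}, $\mathcal M$ is stable under $Z^{\pm1}$. For a homogeneous pair $f$ of degree $d$, Lemma \ref{lem:GJ} gives
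\[
\FF f=q^{-n(n+1)-nd}\,Z^{-1}f^\vee\sum_{r\geq0}\Gamma_r.
\]
If $f\in\mathcal M$, then Theorem \ref{thm:fourier} and restriction to each degree show that $\Gamma_rf^\vee\in\mathcal M$ for all $r$. Taking $r=0$ gives $f^\vee\in\mathcal M$, and repeating the argument gives $\Gamma_rf\in\mathcal M$. So $\mathcal M$ contains all products of the $\Gamma_r$. The $H_d$ and $\Gamma_r$ satisfy \eqref{eq:triangular} with $Q=q$, and hence $H_d\in\mathcal M$ for every $d$. In other words, the indicators of $\MM_n(\OO_E)=\MM_{2n}(\OO)$ match.

By \eqref{eq:degrees}, matching is also preserved by restriction to a fixed value of $\val\det_F$. The functions in $\HH$ that match themselves therefore form a graded subspace that contains $\mathbf 1$. This subspace is stable under $\mathbf z^{\pm1}$. We now apply Lemma \ref{lem:GJ} to $\GL_{2n}(F)$. As before, the subspace is stable under multiplication by each $\mathbf g_r$. By \eqref{eq:triangular} it is all of $\HH$.

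At $u=1$, the two integrals $\Orb(\chi,f)$ are $O(\beta,f)$ and $O(\alpha,f,0)$, because $\epsilon(x)=(-1)^{i_+}$.
\end{proof}

\section{Application to Lubin--Tate intersection numbers}\label{sec:LT}

Let $\beta:(K_1,K_2)\to\mathbb D$ be regular semisimple. Let $\alpha$ be a matching pair, given by \eqref{eq:split} with $a=w$, and let $P$ be the characteristic polynomial of $w$.

The pair $\beta$ generates a quaternion algebra over $L=F[w]$ that depends only on the invariant \cite[Prop.~2.5.6]{HL}. It lies in $\mathbb D$, so it is a division algebra. Hence $P$ is irreducible. Since this algebra cannot act on $F^{2n}$, the polynomial $P$ is not of norm type. By Lemma \ref{lem:orbits}, both $r_L$ and the normalized valuation of $D(w)$ in $L$ are odd. Thus $\delta(w)$ is odd. It also follows that $w$ is integral over $\OO$, for otherwise $D(w)$ would have the valuation of $w^2$. We may therefore take $w\in\MM_n(\OO)$, as in Section \ref{sec:profiles}.

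Put
\[
c_n=\frac{\#\GL_{2n}(\OO/\pi)}{\#\GL_n(\OO_1/\pi)\cdot\#\GL_n(\OO_2/\pi)}.
\]
In our coordinates, the intersection formula of Howard and Li \cite[Thm.~A]{HL} states that
\begin{equation}\label{eq:HL}
I(\beta)=c_n\int_{\GL_{2n}(\OO)}\frac{d^\times x}{|\Res(P,\chi_x)|}.
\end{equation}
Here $\chi_x$ is computed on the first side and $\GL_{2n}(\OO)$ has volume $1$. Their formula has an additional factor $|\mathrm{disc}\,K_2|^{-n^2/2}$. It cancels against the change of variable $a\mapsto(a-\bar\zeta)/(\zeta-\bar\zeta)$, because the discriminants of $K_2$ and $K_3$ have the same valuation.

\begin{theorem}\label{thm:AFL}
For every $f\in\HH$,
\[
\frac1{\log q}\,\frac d{ds}\Big|_{s=0}O(\alpha,f,s)=r_L\,c_n\int_{\GL_{2n}(F)}\frac{f(x)\,d^\times x}{|\Res(P,\chi_x)|}.
\]
For $f=\mathbf 1$, both sides equal $r_L\,I(\beta)$.
\end{theorem}
\begin{proof}
Define $\psi(\Lambda)=\sum_{\Lambda_3}(-1)^{\deg\Lambda_3}f(\Lambda_3,\Lambda)$, where $\Lambda_3$ runs over the $\OO_3$-lattices in $V$. Then $\phi=(-1)^{\deg}\psi$ is admissible. For $\Lambda_0=\Lambda_w(A,B)$, the indices in Definition \ref{def:orb} are
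\[
i_+=\deg\Lambda_3-2\deg A,\qquad i_-=\deg\Lambda_3-2\deg B+\delta(w).
\]
With the measure of that definition, $\vol(L^\times/\pi^{\mathbb Z})=n/r_L$. Hence
\[
O(\alpha,f,s)=\frac{r_L}n\sum_{(A,B)/\pi}\psi(\Lambda_w(A,B))\,q^{(\delta(w)/2+\deg A-\deg B)s}.
\]
By Corollary \ref{cor:margins} and Theorem \ref{thm:res},
\begin{equation}\label{eq:derivative}
\frac1{\log q}\,\frac d{ds}\Big|_{s=0}O(\alpha,f,s)=\frac{r_L}\kappa\int_{\MM_n(F)}\frac{\omega^\phi_a(-1)}{|\det P(a)|}\,da.
\end{equation}

We now move this integral to the first side. Put $J(\chi)=|\Res(P,\chi)|^{-1}$ if $\val\Res(D,\chi)$ is even, and $J(\chi)=0$ otherwise. This function is bounded on bounded sets. The parity condition changes neither integral: it holds for all regular $x$ on the first side, and $\omega_a^\phi(-1)$ vanishes when it fails. Let $\kappa_G$ be the volume of $\GL_n(\OO_{K'})\times\GL_n(\OO_{K''})$ for the additive measure on $\MM_n(K')\times\MM_n(K'')$. On each side, consider
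\begin{equation}\label{eq:both}
\frac1{\kappa_G}\int_\VV\epsilon(x)f(x)J(\chi_x)\,|{\det}_Fx|^{-2n}\,dx.
\end{equation}

On the first side, \eqref{eq:both} is $c_n$ times the integral in the theorem. On the second side $\kappa_G=\kappa^3$. In the coordinates $x_2=x_1(\zeta-a)h$ we have
\[
|{\det}_Fx|^{-2n}dx=\kappa^2\,d^\times x_1\,d^\times h\,da,
\]
where $d^\times x_1$ gives $\GL_n(\OO_3)$ volume $1$. Integration over $x_1$ produces $\psi(\Lambda_a(\OO^n,h\OO^n))$, and integration over $h$ then produces $\omega^\phi_a(-1)$. So $r_L$ times \eqref{eq:both} is the right side of \eqref{eq:derivative}.

It remains to see that \eqref{eq:both} has the same value on both sides. Integration along the fibres of $x\mapsto\chi_x$ writes it as
\[
\int j(\chi)\,J(\chi)\,\Orb(\chi,f)|_{u=1}\,d\chi.
\]
Up to a factor that depends only on $L$, the Jacobian $j(\chi)$ is $|\det_Fx|^{-2n}$ times the absolute determinant, with respect to the standard lattices, of the exact sequence of tangent spaces
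\[
0\to L\to\mathrm{Lie}\,G\to\VV\to F^n\to0
\]
at a point $x$ of the orbit. This number can be computed over $K_1$, at any $K_1$-point of the orbit, because the volume forms involved are invariant. Over $K_1$ the two sides are isomorphic, together with their standard lattices. Hence $j(\chi)$ is the same on both sides when $\chi$ is of norm type. By Theorem \ref{thm:FL}, the orbital integrals agree for such $\chi$ and vanish for all others. This proves the first assertion, and \eqref{eq:HL} gives the second.
\end{proof}

\begin{remark}\label{rem:components}
In \cite{HL,LM} the intersection is taken on the whole Rapoport--Zink space, modulo a discrete subgroup of $L^\times$. We follow \cite{LM}, where this subgroup is generated by a uniformizer. The components of the space are Lubin--Tate spaces indexed by height. The cycle for $K_2$ meets all of them, and the cycle for $K_1$ meets every second one. A uniformizer of $L$ has height $2r_L$, so the quotient has $r_L$ pieces. Each piece comes from a conjugate of $\beta$ and has length $I(\beta)$ by \eqref{eq:HL}. The total is $r_LI(\beta)$.

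Li and Mihatsch also reduce the non-basic version of the conjecture to the basic one, assuming the biquadratic fundamental lemma for the full Hecke algebra. Theorem \ref{thm:FL} supplies that assumption.
\end{remark}

\begin{corollary}\label{cor:HL}
For a $w$-stable lattice $A\subset F^n$, let $\lambda(A)$ be the type of the $\OO_3$-module $A/D(w)A$. Then
\[
I(\beta)=\frac1n\sum_{A/\pi}\frac{\partial}{\partial t}\Big|_{t=-1}\tilde H_{\lambda(A)}(t,1;q).
\]
\end{corollary}
\begin{proof}
Take $f=\mathbf 1$ in the expression for $O(\alpha,f,s)$ in the proof of Theorem \ref{thm:AFL}, and sum over $B$ with Example \ref{eg:unit}.
\end{proof}

\begin{example}
Suppose that $\OO[w]=\OO_L$. As $w$ lies in the maximal ideal, $L/F$ is totally ramified. There are $n$ classes of lattices $A$, and each module $A/D(w)A$ is cyclic of length $\delta(w)$. Each flag polynomial is then $1+t+\cdots+t^{\delta(w)}$, and $I(\beta)=(\delta(w)+1)/2$.
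\end{example}

\end{document}
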